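\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Step}{\textsc{Step}}
\newcommand{\Solve}{\textsc{Solve}}

\title{Minimum-Cost Flow in Almost-Linear Time\\ for Numbers of Any Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that computes an exact minimum-cost flow in a directed graph with $m$ edges and $L$-bit integral demands, capacities and costs in $(mL)^{1+o(1)}$ bit operations. This is almost linear in the length of the input for every $L$. The previous bounds were $m^{1+o(1)}L^2$, by van den Brand et al.\ [FOCS '23], and $\widetilde O(m^2L)$, by Orlin [Oper.\ Res.\ '93]. The worst-case running time on inputs of $N=\Theta(mL)$ bits therefore falls from $N^{3/2}$ to $N^{1+o(1)}$.

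The algorithm is a reduction to instances with short numbers. Scaling both capacities and costs produces a two-dimensional grid of subproblems. Our main contribution is a way to sweep a $k\times k$ grid so that every edge takes part in only $O(k)$ of its $k^2$ subproblems. Applying the sweep recursively bounds both the number of subproblems and the cost of the long arithmetic.
\end{abstract}

\section{Introduction}

In the \emph{minimum-cost flow problem} we are given a directed graph $G=(V,E)$ with $m$ edges, together with integral demands $d$, capacities $u$ and costs $c$. We must find a cheapest flow $0\le f\le u$ that routes $d$. If the numbers are written with $L\ge\log m$ bits each, the input has length $N=\Theta(mL)$.

For polynomially bounded numbers, the complexity of the problem is known up to subpolynomial factors. Chen et al.~\cite{CKL22} gave a randomized algorithm with running time $m^{1+o(1)}$, and van den Brand et al.~\cite{BCK23} gave a deterministic one. For capacities up to $U$ and costs up to $C$, their bound is $m^{1+o(1)}\log U\log C$, that is, $m^{1+o(1)}L^2$. This is almost linear in $N$ only when $L=m^{o(1)}$. Long numbers arise when the data encode priorities or are floating-point numbers of wide range. They are also what makes flow problems P-complete~\cite{GSS82}.

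The classical remedy for long numbers is a strongly polynomial algorithm. The fastest published one is Orlin's~\cite{Orl93}, which performs $\widetilde O(m^2)$ arithmetic operations and hence $\widetilde O(m^2L)$ bit operations. For $L=m$, both approaches take time about $m^3=N^{3/2}$.

In this paper we show that minimum-cost flow can be solved deterministically in time $N^{1+o(1)}$, whatever the relation between $m$ and $L$.

\paragraph{Paper Organization.}
The rest of this introduction discusses earlier algorithms for long numbers (Section~\ref{sec:earlier}), our results (Section~\ref{sec:results}), our approach (Section~\ref{sec:approach}) and related work (Section~\ref{sec:related}). Section~\ref{sec:prelim} has preliminaries and Section~\ref{sec:overview} a technical overview. Section~\ref{sec:framework} sets up the flow framework, Section~\ref{sec:kernels} constructs the subproblems, and Section~\ref{sec:sweep} analyzes the sweep and proves the main theorem. Section~\ref{sec:apps} derives two corollaries.

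\subsection{Algorithms for Long Numbers}\label{sec:earlier}

\paragraph{Scaling and Interior Point Methods.}
Capacity scaling~\cite{EK72} and cost scaling~\cite{BJ92} reveal one kind of data a bit at a time. If only one kind is long, this gives about $L$ subproblems with short numbers. If both are long, each phase of one scaling needs a complete run of the other, which gives about $L^2$ subproblems on the whole graph. This nesting is the source of the factor $\log U\log C$ in~\cite{CKL22,BCK23}. Interior point methods such as~\cite{BLL21} need only about $L$ phases. However, their arithmetic is on numbers with $\Omega(L)$ bits, so their bit complexity is again at least quadratic in $L$.

\paragraph{Strongly Polynomial Algorithms.}
The algorithms of Tardos~\cite{Tar85} and Orlin~\cite{Orl93} repeatedly delete or contract an edge whose status in the optimum has become certain. Their running time does not depend on $L$ when arithmetic has unit cost, but it is quadratic in the size of a sparse graph. The same is true of the best published strongly polynomial bounds for maximum flow~\cite{Orl13,DOSV25}.

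\subsection{Our Results}\label{sec:results}

\begin{theorem}[Min-cost flow]\label{thm:main}
There is a deterministic algorithm that, given an $m$-edge directed graph with integral demands, capacities and costs of absolute value less than $2^L$, computes an integral minimum-cost flow and optimal vertex potentials, or reports that no feasible flow exists. It uses
\[
m^{1+o(1)}\cdot L\cdot 2^{O(\sqrt{\log L})}=(mL)^{1+o(1)}
\]
bit operations.
\end{theorem}

The bound is optimal up to subpolynomial factors. For $L\le m^{O(1)}$ it equals $m^{1+o(1)}\log(UC)$, so the product of the two logarithms is replaced by their sum. Up to subpolynomial factors, it is also the bit complexity that a strongly polynomial algorithm with $m^{1+o(1)}$ operations on $O(L)$-bit numbers would have.

Capacities and demands can be charged at their individual lengths.

\begin{corollary}[Capacities of different lengths]\label{cor:lengths}
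Let $N_u=\sum_e\log(2+u_e)+\sum_v\log(2+|d_v|)$, and let the costs be at most $C\ge2$ in absolute value. A minimum-cost flow can be computed deterministically in $(N_u+m\log C)^{1+o(1)}$ bit operations.
\end{corollary}

We also solve floating-point instances exactly, with no dependence on the range of the exponents.

\begin{corollary}[Floating-point data]\label{cor:float}
Suppose every demand, capacity and cost has the form $a2^b$ with integers $a,b$ and $|a|<2^p$, and that $K$ distinct exponents $b$ occur. After the exponents are sorted and their consecutive differences are computed, $(mKp)^{1+o(1)}$ bit operations suffice to detect infeasibility or to find an exact optimum. The optimum is output as a forest, together with a label ``empty'' or ``saturated'' for every other edge.
\end{corollary}

For short mantissas this is $m^{2+o(1)}$ in the worst case. Orlin's algorithm has about the same number of operations, but on these inputs an exact operation can involve $\Omega(m)$ bits.

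Theorem~\ref{thm:main} has three limitations. It is not strongly polynomial, since its operation count grows with $L$. It gives no speedup for polynomially bounded numbers, and it inherits the factor $m^{o(1)}$ from~\cite{BCK23}. Finally, it charges every cost at the length of the longest one, even in Corollary~\ref{cor:lengths}.

\subsection{Our Approach}\label{sec:approach}

\paragraph{A grid of subproblems.}
We cut the digits of the flows into $k$ windows, and likewise the digits of the reduced costs. A flow window and a cost window define a subproblem whose numbers have $O(L/k)$ bits. If every subproblem contained every edge, the total size of the subproblems would be about $kmL$, and recursion would give the bound $mL^2$ again.

\paragraph{Each edge follows a staircase.}
We show that most edges can be contracted or deleted in most subproblems. The subproblems that need a given edge lie along a monotone staircase in the grid, so there are only $O(k)$ of them. The total size is then $O(mL)$, which is a constant factor more than the size of the input. With $k\approx2^{\sqrt{\log L}}$ the recursion has depth about $\sqrt{\log L}$, and we solve its leaves with the algorithm of~\cite{BCK23}.

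\subsection{Additional Related Work}\label{sec:related}

\paragraph{Almost-linear time flows.}
Later work has simplified the algorithm of~\cite{CKL22}, reduced its subpolynomial factor and made it dynamic~\cite{CKL24,BCK24,KMPS26,LW26}. To our knowledge, none of it gives bit complexity below quadratic in $L$ when both capacities and costs are long. Our reduction can use any minimum-cost flow algorithm at its leaves.

\paragraph{Sources of the techniques.}
Ahuja et al.~\cite{AGOT92} scale both kinds of data together. Michail~\cite{Mic07} runs a scaling algorithm on exponentially large matching weights without long arithmetic. Deleting and contracting edges by proximity comes from~\cite{Tar85,Orl93}, and Lemmas~\ref{lem:short} and~\ref{lem:exclusion} are proximity arguments in the style of~\cite{CGST86}. The choice between a cycle and a cut through an edge is Minty's painting lemma~\cite{Min60}. Recursing on leading digits is the idea behind fast gcd algorithms~\cite{Leh38,Sch71}. Splitting the edges among subproblems by strong components appears, for one parameter, in~\cite{Tar83}. The staircase picture was suggested by the near-monotonicity of the central path~\cite{VY96}. What is new here is the two-parameter sweep and the bound on the number of its subproblems that contain an edge.

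\section{Preliminaries}\label{sec:prelim}

\paragraph{General notation.}
Logarithms are in base $2$, and $[k]=\{1,\dots,k\}$. Floors and inequalities of vectors are entrywise.

\paragraph{Graphs.}
Graphs are directed and may have parallel edges and loops. We discard isolated vertices, so a graph with $m$ edges has at most $2m$ vertices. The incidence matrix $B$ is given by $(B\pi)_e=\pi_v-\pi_w$ for $e=(v,w)$. A flow $f$ \emph{routes} $d$ if $B^\top f=d$, and it is a \emph{circulation} if $B^\top f=0$.

\paragraph{Cycles.}
A cycle may traverse an edge forward or backward. Every circulation $\Delta$ is a sum of at most $m$ flows on simple cycles that are \emph{conformal}: their forward edges have $\Delta_e>0$ and their backward edges have $\Delta_e<0$. If $s'-s=B\pi$, then every cycle satisfies
\begin{equation}\label{eq:cycle}
\sum_{\text{forward}}s'_e-\sum_{\text{backward}}s'_e=\sum_{\text{forward}}s_e-\sum_{\text{backward}}s_e .
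\end{equation}
We use cycle canceling with dynamic trees.

\begin{lemma}[\cite{ST83}]\label{lem:acyclic}
Given an integral vector $g\ge0$ on $m$ edges, $O(m\log m)$ additions, subtractions and comparisons suffice to find an integral circulation $0\le h\le g$ such that the support of $g-h$ has no directed cycle.
\end{lemma}

\paragraph{Computational Model.}
We count bit operations on a random-access machine. A \emph{simple operation} is an addition, subtraction, comparison or shift, or a multiplication by an $O(\log m)$-bit integer. On $\ell$-bit numbers it costs $\ell\log^{O(1)}(m\ell)$. Outside calls to the following theorem, we use only simple operations.

\begin{theorem}[{\cite[Theorem 1.1]{BCK23}}]\label{thm:base}
A deterministic algorithm computes an exact, integral minimum-cost flow in an $m$-edge graph in time $m^{1+o(1)}\log U\log C$, where the integral demands and capacities are bounded by $U$ and the integral costs by $C$ in absolute value.
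\end{theorem}

This algorithm works with words of polylogarithmic length. We need only the following consequence. There is a nondecreasing function $\varphi(m)=m^{o(1)}$ such that instances with $m$ edges and $\ell$-bit numbers can be solved in $m\varphi(m)(\ell+\log m)^{O(1)}$ bit operations.

\section{Technical Overview}\label{sec:overview}

After a standard transformation, the algorithm holds a flow $x\ge0$ and reduced costs $s\ge0$. It may add a circulation to $x$ and a potential difference to $s$. Its goal is to make $x_es_e=0$ on every edge. One \emph{step}, with thresholds $P$ and $Q$, solves this problem exactly for the leading digits $\lfloor x/P\rfloor$ and $\lfloor s/Q\rfloor$. Afterwards no edge has both $x_e\ge P$ and $s_e\ge Q$. The sweep lowers $Q$ in an outer loop and $P$ in an inner loop.

\paragraph{Shrinking a step.}
In a step, edges with very large flow can be contracted and edges with very large reduced cost can be deleted. This shortens the numbers. It does not remove enough edges, because an edge on which both values are small would stay in every step. We therefore also contract an edge that \emph{could} be given a large flow by pushing around a cycle, and we delete an edge that \emph{could} be given a large reduced cost by shifting potentials across a cut. Two computations of strong components identify these edges. We call the remaining graph the \emph{kernel} of the step.

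\paragraph{Counting the kernels of an edge.}
An edge in the kernel passes both tests. Since it was not deleted, some approximate solution gives it flow at least $P$. Since it was not contracted, another gives it reduced cost at least $Q$. A proximity argument shows that two approximate solutions cannot give one edge a large flow and a large reduced cost. So an edge cannot lie both in a kernel with large $P$ and small $Q$ and in a kernel with small $P$ and large $Q$. This confines it to a staircase.

\paragraph{Skewing the grid.}
Here ``large'' must mean large compared with the error of the approximate solution. On a rectangular grid, a reduced cost of size $Q$ may be only a rounding error from the preceding step. We avoid this by making $Q$ slightly \emph{coarser} at each step of the inner loop. The preceding step has then resolved the costs more finely than the current step needs.

\section{Flow Framework}\label{sec:framework}

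\begin{definition}[Pairs and moves]
A \emph{pair} on a graph $H$ is $z=(x,s)$ with $x,s\in\Z_{\ge0}^{E(H)}$. A \emph{move} $(\Delta,\pi)$ consists of an integral circulation $\Delta$ and integral potentials $\pi$ such that $(x+\Delta,\,s+B\pi)$ is again a pair. Two pairs are \emph{equivalent} if a move leads from one to the other.

A pair is \emph{$(X,S)$-clear} if no edge has both $x_e\ge X$ and $s_e\ge S$. An edge is \emph{violated} if $x_e>0$ and $s_e>0$. A \emph{solution} is a move that leads to a pair with no violated edge, that is, to a $(1,1)$-clear pair.
\end{definition}

An $(X,S)$-clear pair is also $(X',S')$-clear for all $X'\ge X$ and $S'\ge S$. By complementary slackness, if $(\Delta,\pi)$ is a solution, then $x+\Delta$ minimizes the cost $s$ among the nonnegative flows that route $B^\top x$.

\begin{lemma}[Reduction to pairs]\label{lem:reduce}
With $O(m)$ simple operations, an instance of Theorem~\ref{thm:main} reduces to finding a solution for a pair with $O(m)$ edges and entries of $L+O(\log m)$ bits.
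\end{lemma}

\begin{proof}
Replace each edge $e=(v,w)$ by a new vertex $e$ and two edges. The edge $(v,e)$ has $x=0$ and $s=2^L+c_e$. The edge $(w,e)$ has $x=u_e$ and $s=2^L$. Add a vertex $r$, and for each $v\in V$ add \emph{artificial} edges $(v,r)$ and $(r,v)$. They have $x=\max(d_v,0)$ and $x=\max(-d_v,0)$ respectively, and $s=\Lambda:=4m2^L$.

A nonnegative flow that routes $B^\top x$ puts some $f_e\in[0,u_e]$ on $(v,e)$ and $u_e-f_e$ on $(w,e)$. If it uses no artificial edge, then $f$ routes $d$ in $G$ and the cost is $c^\top f$ plus a constant. Every feasible $f$ arises in this way.

Suppose $G$ is feasible but an optimal flow $x'$ uses an artificial edge. Let $x''$ be a flow that uses none. Then $x''-x'$ has a conformal cycle through an artificial edge, and all artificial edges on it are backward. The other edges of the cycle contribute less than $2m\cdot2^{L+1}=\Lambda$ to its cost. So the cycle has negative cost, a contradiction. Hence a solution either proves infeasibility or gives an optimal $f$.

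Finally, $c_e+\pi_v-\pi_w$ is the new value of $s$ on $(v,e)$ minus its new value on $(w,e)$. It is therefore at most $0$ if $f_e>0$ and at least $0$ if $f_e<u_e$. So the potentials are optimal.
\end{proof}

From here to the end of Section~\ref{sec:sweep}, $m$ is the number of edges of this pair, and every pair we consider has $m'\le m$ edges. Let $M$ be the least power of two with $M\ge2m$, and let
\[
\Gamma=2M^3 .
\]

\begin{lemma}[Short numbers]\label{lem:leaf}
A solution for a pair with $m'$ edges and $\ell$-bit entries can be found in $m'\varphi(4m)(\ell+\log m)^{O(1)}$ bit operations. Its entries have $\ell+O(\log m)$ bits.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:base} with demands $B^\top x$, costs $s$ and all capacities $\|x\|_1$. Since $s\ge0$, the uncapacitated problem has an acyclic optimum, and that optimum obeys these capacities. So the resulting flow $x'$ is optimal without capacities too. Its residual graph has each edge forward with cost $s_e$, and backward with cost $-s_e$ if $x'_e>0$. This graph has no negative cycle. Add a root with a zero-cost edge to every vertex, and let $\pi_v$ be the distance from the root to $v$. Then $(x'-x,\pi)$ is a solution.

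To compute $\pi$, apply Theorem~\ref{thm:base} again. Send one unit from the root to every other vertex, with all capacities $2m'$. The cost of such a flow is $\sum_v\pi_v$ plus its cost under the nonnegative reduced costs defined by $\pi$. The second term is zero for the flow on a shortest-path tree, so an optimal flow uses only edges of reduced cost zero. Every vertex is reachable from the root in its support. Summing costs along a search tree in the support gives $\pi$.
\end{proof}

The next lemma shrinks a solution to the scale of the violated edges.

\begin{lemma}[Small solutions]\label{lem:short}
Let $X,S$ be positive integers such that every violated edge of $(x,s)$ has $x_e\le X$ and $s_e\le S$. With $O(m'\log m)$ simple operations, any solution can be turned into one with $\|\Delta\|_\infty\le mX$ and $0\le\pi\le2mS$.
\end{lemma}

\begin{proof}
Write $x'=x+\Delta$ and $s'=s+B\pi$.

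\emph{The circulation.} Let $F$ be the set of violated edges with $\Delta_e<0$. Orient the edges outside $F$ by the sign of $\Delta$, apply Lemma~\ref{lem:acyclic} to $|\Delta|$ on them, and subtract the resulting circulation from $\Delta$. The new flow lies between $x$ and $x'$ on each edge, so it is nonnegative.

Consider a cycle that was subtracted. Its forward edges have $x'_e>0$, so $s'_e=0$. Its backward edges have $x_e>0$ and are not violated, so $s_e=0$. By~\eqref{eq:cycle}, $-\sum_{\text{backward}}s'_e=\sum_{\text{forward}}s_e\ge0$, so $s'$ vanishes on the whole cycle. We therefore still have a solution. Every conformal cycle of the new $\Delta$ meets $F$, which gives $\|\Delta\|_\infty\le\sum_{e\in F}x_e\le mX$. Redefine $x'$ with this $\Delta$.

\emph{The potentials.} Sort the distinct values of $\pi$. Consider a gap of more than $S$ between two consecutive values, and let $U$ be the set of vertices above the gap. An edge leaving $U$ has $s'_e>0$, so $x'_e=0$ and $\Delta_e\le0$. An edge entering $U$ has $s_e>S$, so $x_e=0$ and $\Delta_e=x'_e\ge0$. The net flow of $\Delta$ out of $U$ is zero, so $x'$ vanishes on all these edges.

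Now shrink every such gap to $S$ and translate the minimum to $0$. The new reduced cost of each edge lies between $s_e$ and $s'_e$. It differs from $s'_e$ only where $x'_e=0$. So this is a solution, and there are fewer than $2m$ gaps.
\end{proof}

\section{Kernels}\label{sec:kernels}

\subsection{Contracting and Deleting Edges}

\begin{definition}[Cyclic edges]
For a pair $z=(x,s)$ and thresholds $X,S$, the digraph $R_z(X,S)$ is defined as follows. For each edge $e=(v,w)$ it has a \emph{forward copy} $(v,w)$ if $s_e<S$, and a \emph{backward copy} $(w,v)$ if $x_e\ge X$. The edge $e$ is \emph{$(X,S)$-cyclic} if $s_e<S$ and $v,w$ lie in one strong component of $R_z(X,S)$.
\end{definition}

\begin{definition}[Kernel]\label{def:kernel}
Let $z$ be a pair with a violated edge, and let $X$ and $S$ be the largest values of $x_e$ and of $s_e$ on violated edges. Let $E_c$ be the set of $(M^3X,1)$-cyclic edges, and let $E_d$ be the set of edges that are not $(1,M^3S)$-cyclic. The \emph{kernel} of $z$ is the restriction of $z$ to the graph obtained by contracting $E_c$ and deleting $E_d$.
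\end{definition}

The sets $E_c$ and $E_d$ are disjoint because $R_z(M^3X,1)\subseteq R_z(1,M^3S)$. We note two more facts.
\begin{itemize}
\item An edge with $x_e\ge M^3X$ is not violated, so $s_e=0$. Both its copies lie in $R_z(M^3X,1)$, so it belongs to $E_c$.
\item An edge with $x_e>0$ has $s_e\le S$. Both its copies lie in $R_z(1,M^3S)$, so it does not belong to $E_d$.
\end{itemize}
By the first fact, every copy inside a strong component of $R_z(M^3X,1)$ is a copy of an edge of $E_c$. So the contracted vertex sets are exactly these strong components.

\begin{lemma}[Lifting]\label{lem:kernel}
Every edge of the kernel has $x_e<M^3X$ and $s_e<M^3S$. With $O(m'\log m)$ simple operations we can construct the kernel, and turn any solution for it into a solution for $z$ with $\|\Delta\|_\infty\le M^3X$ and $0\le\pi\le M^3S$.
\end{lemma}

\begin{proof}
The bounds on the entries follow from the first fact and the definition of $E_d$. The construction consists of two computations of strong components. By Lemma~\ref{lem:short}, we may assume that the solution $(\Delta^0,\pi^0)$ for the kernel has $\|\Delta^0\|_\infty\le mX$ and $0\le\pi^0\le2mS$.

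\emph{The circulation.} Extend $\Delta^0$ by zero on $E_d$. Its imbalances sum to zero on each contracted set. Route them on a spanning forest of $E_c$. This gives a circulation $\Delta^1$ on $H$ with $\|\Delta^1\|_\infty\le m^2X$.

In each strong component of $R_z(M^3X,1)$, choose a root, an out-tree and an in-tree. For each $e=(v,w)\in E_c$, take the closed walk that goes from the root to $v$ in the out-tree, along $e$, and back to the root in the in-tree. Let $\chi$ be the sum of the unit flows on these walks. It can be computed from subtree counts. It is supported on $E_c$ and satisfies $\|\chi\|_\infty\le3m$. Also $\chi_e\ge1$ for every $e\in E_c$ that has no backward copy.

Put $\Delta=\Delta^1+m^2X\chi$, so that $\|\Delta\|_\infty\le4m^3X\le M^3X$. An edge of $E_c$ with $x_e<M^3X$ has no backward copy, so $\Delta_e\ge0$. The other edges of $E_c$ have $x_e\ge|\Delta_e|$. Hence $x+\Delta\ge0$.

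\emph{The potentials.} Give each vertex the value of $\pi^0$ on its contracted set, or $0$ if that set was discarded as isolated. Number the strong components of $R_z(1,M^3S)$ by $\tau\in\{0,\dots,2m\}$ so that $\tau$ strictly decreases along every copy that joins two components. Put $\pi=\pi^0+2mS\tau$. Then $0\le\pi\le6m^2S\le M^3S$.

The function $\tau$ takes equal values at the two ends of any edge outside $E_d$. So on the kernel the new pair is the one produced by $(\Delta^0,\pi^0)$, and on $E_c$ the reduced cost stays $0$.

An edge $e=(v,w)\in E_d$ has flow $0$ before the move, by the second fact, and also after it. It remains to check that its reduced cost stays nonnegative. If $s_e\ge M^3S$, this follows from the range of $\pi$. Otherwise its forward copy joins two components, so $\pi_v-\pi_w\ge2mS-2mS=0$.
\end{proof}

\subsection{One Scaling Step}

\begin{definition}[Step]
Let $P,Q\ge1$ be powers of two. Given the current pair $z=(x,s)$, the operation $\Step(P,Q)$ forms $\bar z=(\lfloor x/P\rfloor,\lfloor s/Q\rfloor)$. If $\bar z$ has no violated edge, the step does nothing and its kernel is empty. Otherwise it solves the kernel of $\bar z$, lifts the result to a solution $(\Delta,\pi)$ for $\bar z$ by Lemma~\ref{lem:kernel}, and applies the move $(P\Delta,Q\pi)$ to $z$.
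\end{definition}

The step does not change the remainders $x\bmod P$ and $s\bmod Q$. So its result is a pair, and that pair is $(P,Q)$-clear.

In a step with a nonempty kernel, let $\hat X$ and $\hat S$ be the largest values of $x_e$ and of $s_e$ over the edges with both $x_e\ge P$ and $s_e\ge Q$. The parameters $X,S$ of Definition~\ref{def:kernel} for $\bar z$ satisfy $PX\le\hat X$ and $QS\le\hat S$.

\begin{lemma}[Effect of a step]\label{lem:step}
A step with a nonempty kernel has the following properties.
\begin{enumerate}
\item The flow entries of the kernel are less than $M^3\hat X/P$, and its cost entries are less than $M^3\hat S/Q$.
\item Each $x_e$ changes by at most $M^3\hat X$, and each $s_e$ by at most $M^3\hat S$.
\item If $z$ is $(1,S^+)$-clear, then $\hat S<S^+$ and the new pair is $(1,\Gamma S^+)$-clear.
\end{enumerate}
\end{lemma}

\begin{proof}
Items 1 and 2 follow from Lemma~\ref{lem:kernel}. In item 3 we have $Q\le\hat S<S^+$ by definition. Suppose the new reduced cost of $e$ is at least $\Gamma S^+$. By item 2 the old one was at least $S^+$, so the old flow was $0$. The new flow is therefore a multiple of $P$. It is less than $P$ because the new pair is $(P,Q)$-clear. So it is $0$.
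\end{proof}

Every edge of the kernel has two certificates. They are used only in the analysis.

\begin{lemma}[Certificates]\label{lem:cert}
Let $e$ belong to the kernel of $\Step(P,Q)$ applied to $z$.
\begin{enumerate}
\item If $z$ is $(1,S^+)$-clear, then some pair equivalent to $z$ is $(1,\Gamma S^+)$-clear and has flow at least $P$ on $e$.
\item If $z$ is $(X^+,Q^-)$-clear with $Q^-\le Q$, then some pair equivalent to $z$ is $(\Gamma X^+,Q^-)$-clear and has reduced cost at least $Q$ on $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. If $x_e\ge P$, take $z$ itself. Otherwise $e$ has no backward copy in $R_{\bar z}(1,M^3S)$. Since $e$ was not deleted, its forward copy lies on a simple directed cycle of that digraph. Push $P$ units around this cycle. Edges used backward have flow at least $P$, so the result is a pair. Edges used forward have reduced cost less than $QM^3S\le M^3\hat S<\Gamma S^+$, and no other edge gains flow. So the result is $(1,\Gamma S^+)$-clear.

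2. The hypothesis gives $\hat X<X^+$. If $s_e\ge Q$, take $z$ itself. Otherwise $e=(v,w)$ has a forward copy in $R_{\bar z}(M^3X,1)$. Since $e$ was not contracted, the set $U$ of vertices reachable from $w$ in that digraph does not contain $v$. Lower the potentials on $U$ by $Q$.

An edge leaving $U$ loses $Q$. It has no forward copy, so its reduced cost was at least $Q$, and the result is a pair. An edge entering $U$, such as $e$, gains $Q$. It has no backward copy, so its flow is less than $PM^3X\le M^3\hat X<\Gamma X^+$. No other reduced cost changes. So the result is $(\Gamma X^+,Q^-)$-clear.
\end{proof}

\section{Analyzing the Skewed Sweep}\label{sec:sweep}

Let $L\ge2$ bound the bit length of the initial pair. Fix
\[
k=2^{\lceil\sqrt{\log L}\rceil+2},\qquad L_0=k^3\log\Gamma .
\]
The following procedure returns a solution for a pair $z$ whose entries are less than $2^\ell$.

\medskip
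\noindent\fbox{\parbox{0.96\textwidth}{
$\Solve(z,\ell)$
\begin{enumerate}
\item If $\ell\le L_0$, return the solution given by Lemma~\ref{lem:leaf}.
\item Let $W=2^{\lceil\ell/k\rceil}$. For $i,j\in[k]$, let
\[
P_i=W^{k-i},\qquad
Q_{i,j}=\begin{cases}\Gamma^{\,i}\,W^{k-j}&\text{if }j<k,\\ 1&\text{if }j=k.\end{cases}
\]
\item For $j=1,\dots,k$, and for $i=1,\dots,k$ within each $j$, apply $\Step(P_i,Q_{i,j})$ to the current pair. Solve its kernel by $\Solve(\,\cdot\,,4\ell/k)$.
\item Return the sum of the moves made.
\end{enumerate}}}
\medskip

We refer to $\Step(P_i,Q_{i,j})$ as step $(i,j)$. The last step is $\Step(1,1)$, so the procedure returns a solution provided that the kernels satisfy the length bound of the recursive calls. When $\ell>L_0$ we have
\begin{equation}\label{eq:W}
W\ge\Gamma^{k^2}\ge\Gamma^{2k}.
\end{equation}

\subsection{Kernels Have Short Numbers}

\begin{lemma}[Invariants]\label{lem:inv}
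Just before step $(i,j)$, the current pair has the following properties.
\begin{enumerate}
\item All its entries are less than $W^{k+1}$.
\item If $i\ge2$, it is $(P_{i-1},Q_{i-1,j})$-clear.
\item If $j\ge2$, it is $(1,W^{k-j+2}/\Gamma)$-clear.
\end{enumerate}
Consequently the entries of every kernel are less than $W^3\le2^{4\ell/k}$.
\end{lemma}

\begin{proof}
The entries start below $W^k$. By Lemma~\ref{lem:step}(2), a step multiplies the largest entry by at most $\Gamma$. There are $k^2$ steps, so item 1 follows from~\eqref{eq:W}. Item 2 is the outcome of the preceding step.

After step $(k,j-1)$ the pair is $(1,\Gamma^kW^{k-j+1})$-clear. By Lemma~\ref{lem:step}(3), before step $(i,j)$ it is $(1,\Gamma^{k+i-1}W^{k-j+1})$-clear. Item 3 follows because $\Gamma^{k+i}\le W$.

Now suppose the kernel of step $(i,j)$ is nonempty. Items 1 and 2, together with $Q_{i-1,j}\le Q_{i,j}$, give $\hat X<W^{k-i+2}=W^2P_i$. Items 1 and 3 give $\hat S<W^{k-j+2}\le W^2Q_{i,j}$. By Lemma~\ref{lem:step}(1), the entries of the kernel are less than $M^3W^2\le W^3$. Finally, $3\lceil\ell/k\rceil\le4\ell/k$ because $\ell/k\ge3$.
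\end{proof}

\subsection{Each Edge Lies in Few Kernels}

\begin{lemma}[Exclusion]\label{lem:exclusion}
Let $(x,s)$ and $(x',s')$ be equivalent pairs that are both $(X,S)$-clear. Then no edge $e$ has both $x_e\ge MX$ and $s'_e\ge MS$.
\end{lemma}

\begin{proof}
Suppose $e$ is such an edge. Then $x'_e<X$, so the circulation $x-x'$ exceeds $(M-1)X\ge mX$ on $e$. In a conformal decomposition of $x-x'$, some cycle traverses $e$ forward and carries at least $X$. Each forward edge $a$ of this cycle has $x_a\ge X$, so $s_a<S$. Each backward edge $a$ has $x'_a\ge X$, so $s'_a<S$. By~\eqref{eq:cycle},
\[
s'_e\le\sum_{\text{forward}}s'_a\le\sum_{\text{forward}}s_a+\sum_{\text{backward}}s'_a<mS,
\]
a contradiction.
\end{proof}

\begin{lemma}[Staircase]\label{lem:stair}
In one call of $\Solve$, each edge lies in the kernels of fewer than $4k$ of the $k^2$ steps.
\end{lemma}

\begin{proof}
We claim that no edge $e$ lies in the kernels of two steps $(i,j)$ and $(i',j')$ with $i'\ge i+2$ and $j'\le j-2$. Suppose it does. Then $j\ge2$, $i'\ge2$ and $j'<k$. Set
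\[
X=\Gamma P_{i'-1},\qquad S=Q_{i'-1,j'} .
\]

Apply Lemma~\ref{lem:cert}(1) to step $(i,j)$, using Lemma~\ref{lem:inv}(3). It gives a $(1,W^{k-j+2})$-clear pair $(x,s)$ with $x_e\ge P_i$. Since $X\ge1$ and $S\ge W^{k-j'}\ge W^{k-j+2}$, this pair is $(X,S)$-clear. By~\eqref{eq:W},
\[
x_e\ge P_i\ge WP_{i'-1}\ge\Gamma X\ge MX .
\]

Apply Lemma~\ref{lem:cert}(2) to step $(i',j')$, using Lemma~\ref{lem:inv}(2). It gives an $(X,S)$-clear pair $(x',s')$ with
\[
s'_e\ge Q_{i',j'}=\Gamma S\ge MS .
\]
The equality here is where the skew is used.

Both pairs are equivalent to the input of the call, and hence to each other. This contradicts Lemma~\ref{lem:exclusion} and proves the claim.

By the claim, at most two steps with a given value of $i+j$ have $e$ in their kernel. There are $2k-1$ possible values of $i+j$.
\end{proof}

\subsection{Running Time}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
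Apply Lemma~\ref{lem:reduce}. This changes $m$ by a constant factor and adds $O(\log m)$ to $L$, which does not affect the claimed bound. Then call $\Solve(z,L)$. It is correct by Lemma~\ref{lem:inv} and induction on the recursion.

Calls at depth $t$ have length parameter $\ell_t=(4/k)^tL$. By Lemma~\ref{lem:stair}, their total number of edges is at most
\begin{equation}\label{eq:edges}
(4k)^t\,m=16^t\,\frac{mL}{\ell_t}.
\end{equation}
Let $D$ be the first depth with $\ell_D\le L_0$. Since $k/4\ge2^{\sqrt{\log L}}$, we have $D\le\lceil\sqrt{\log L}\rceil$. Also $\ell_D\ge1$, because either $D=0$ or $\ell_D>4L_0/k$.

Consider a call at depth $t<D$ with $m'$ edges. Outside its recursive calls it makes $O(k^2m'\log m)$ simple operations. By Lemmas~\ref{lem:leaf}, \ref{lem:kernel} and~\ref{lem:inv}, all pairs and moves that it handles have $O(\ell_t)$-bit entries. By~\eqref{eq:edges}, the calls at depth $t$ together cost at most
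\[
k^2\,16^t\,mL\log^{O(1)}(mL).
\]
By Lemma~\ref{lem:leaf} and~\eqref{eq:edges}, the calls at depth $D$ together cost at most
\[
16^D\,mL\,\varphi(4m)\,L_0^{O(1)} .
\]
Both $k$ and $16^D$ are $2^{O(\sqrt{\log L})}$, and $L_0=O(k^3\log m)$. The total is therefore
\[
mL\cdot\varphi(4m)\cdot2^{O(\sqrt{\log L})}\cdot\log^{O(1)}m. \qedhere
\]
\end{proof}

\section{Unequal Lengths and Floating-Point Data}\label{sec:apps}

In both proofs we may assume $\sum_vd_v=0$, since otherwise the instance is infeasible. For floating-point data this is tested on the integral instance constructed below.

\begin{proof}[Proof of Corollary~\ref{cor:lengths}]
Add a vertex $r$. Add an edge $(r,v)$ of capacity $d_v$ whenever $d_v>0$, and an edge $(v,r)$ of capacity $-d_v$ whenever $d_v<0$. Give the new edges cost $-(mC+1)$. As in Lemma~\ref{lem:reduce}, a minimum-cost circulation saturates them if and only if the instance is feasible. In that case its restriction to $G$ is an optimal flow. The new graph has at most $3m$ edges.

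Let $u^{(t)}$ be the capacities rounded down to multiples of $2^{2^t-1}$. Then $u^{(0)}=u$, and $u^{(T)}=0$ for some $T=O(\log N_u)$. We compute an optimal circulation for each $u^{(t)}$, for $t=T,\dots,0$.

Let $f$ be optimal for $u^{(t+1)}$, and let $f'$ be an optimum for $u^{(t)}$ that is closest to $f$ in $\ell_1$. Every conformal cycle of $f'-f$ has negative cost, since otherwise we could move $f'$ closer to $f$. As $f$ is optimal, each such cycle has a forward edge with $f_e=u^{(t+1)}_e$. Hence
\[
\|f'-f\|_\infty\le\|u^{(t)}-u^{(t+1)}\|_1\le3m\,2^{2^{t+1}} .
\]
So it suffices to solve the residual instance of $f$ under $u^{(t)}$, with all capacities capped at this value.

That instance uses only edges with $u^{(t)}_e>0$, and there are $O(\min(m,N_u/2^t))$ of them. Its numbers have $O(2^t+\log(mC))$ bits. The product of these two quantities is $O(N_u+m\log(mC))$. Applying Theorem~\ref{thm:main} for each $t$ gives the claimed bound. Forming the instances and updating $f$ stay within this bound, because $0\le f\le u$.
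\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:float}]
There are at most $4m$ input numbers. Let $g=p+\lceil\log(4m)\rceil$. Split the sorted exponents into clusters at the gaps larger than $g$. Shrink each of these gaps to $g$ and translate the least exponent to $0$. This produces an integral instance with $O(Kg)$-bit numbers.

The change preserves the sign of every $\{0,\pm1\}$-combination of the input numbers. Indeed, the terms from a cluster with least exponent $b$ sum to a multiple of $2^b$. In both instances, the terms from lower clusters sum to less than $4m\,2^{p+b-g}\le2^b$ in absolute value. So the sign is determined by the highest cluster with a nonzero sum, and each cluster is only rescaled by a positive factor. In particular feasibility is preserved, because the cut conditions for feasibility are sign conditions on such combinations.

Solve the integral instance by Theorem~\ref{thm:main}. Call an edge \emph{free} if its flow is strictly between its bounds. Any cycle of free edges has cost zero. Insert the free edges one at a time into a dynamic forest~\cite{ST83}. Whenever an edge closes a cycle, push flow around the cycle until some edge reaches a bound, and leave that edge out of the forest. After $O(m\log m)$ simple operations we have an optimal flow in which every edge outside a forest is empty or saturated.

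Use the same forest and labels for the original data. The imbalance of each tree, and the flow and remaining capacity of each forest edge, are $\{0,\pm1\}$-combinations of demands and capacities. The coefficients are the same in both instances. So the resulting flow is feasible and has the same residual graph. The cost of a simple residual cycle is a $\{0,\pm1\}$-combination of costs, so no such cycle is negative. The flow is therefore optimal.
\end{proof}

\begin{thebibliography}{KMPS26}\small

\bibitem[AGOT92]{AGOT92} R.~K. Ahuja, A.~V. Goldberg, J.~B. Orlin, R.~E. Tarjan. Finding minimum-cost flows by double scaling. \emph{Math. Programming} 53, 1992.

\bibitem[BCK+23]{BCK23} J.~van den Brand, L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, S.~Sachdeva, A.~Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. \emph{FOCS}, 2023. arXiv:2309.16629.

\bibitem[BCK+24]{BCK24} J.~van den Brand, L.~Chen, R.~Kyng, Y.~P. Liu, S.~Meierhans, M.~Probst Gutenberg, S.~Sachdeva. Almost-linear time algorithms for decremental graphs: min-cost flow and more via duality. \emph{FOCS}, 2024. arXiv:2407.10830.

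\bibitem[BJ92]{BJ92} R.~G. Bland, D.~L. Jensen. On the computational behavior of a polynomial-time network flow algorithm. \emph{Math. Programming} 54, 1992.

\bibitem[BLL+21]{BLL21} J.~van den Brand, Y.~T. Lee, Y.~P. Liu, T.~Saranurak, A.~Sidford, Z.~Song, D.~Wang. Minimum cost flows, MDPs, and $\ell_1$-regression in nearly linear time for dense instances. \emph{STOC}, 2021.

\bibitem[CGST86]{CGST86} W.~Cook, A.~M.~H. Gerards, A.~Schrijver, \'E.~Tardos. Sensitivity theorems in integer linear programming. \emph{Math. Programming} 34, 1986.

\bibitem[CKL+22]{CKL22} L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. \emph{FOCS}, 2022. arXiv:2203.00671.

\bibitem[CKL+24]{CKL24} L.~Chen, R.~Kyng, Y.~P. Liu, S.~Meierhans, M.~Probst Gutenberg. Almost-linear time algorithms for incremental graphs: cycle detection, SCCs, $s$-$t$ shortest path, and minimum-cost flow. \emph{STOC}, 2024. arXiv:2311.18295.

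\bibitem[DOSV25]{DOSV25} D.~Dadush, J.~B. Orlin, A.~Sidford, L.~A. V\'egh. From incremental transitive cover to strongly polynomial maximum flow. arXiv:2510.20368, 2025.

\bibitem[EK72]{EK72} J.~Edmonds, R.~M. Karp. Theoretical improvements in algorithmic efficiency for network flow problems. \emph{J. ACM} 19, 1972.

\bibitem[GSS82]{GSS82} L.~M. Goldschlager, R.~A. Shaw, J.~Staples. The maximum flow problem is log space complete for P. \emph{Theoret. Comput. Sci.} 21, 1982.

\bibitem[KMPS26]{KMPS26} R.~Kyng, S.~Meierhans, M.~Probst Gutenberg, A.~Sulser. A simpler and faster min-cost flow solver via min-ratio cycles from distance oracles. arXiv:2609.23852, 2026.

\bibitem[Leh38]{Leh38} D.~H. Lehmer. Euclid's algorithm for large numbers. \emph{Amer. Math. Monthly} 45, 1938.

\bibitem[LW26]{LW26} J.~Li, A.~Wice. Maximum flow without the outer IPM. arXiv:2608.17384, 2026.

\bibitem[Mic07]{Mic07} D.~Michail. Reducing rank-maximal to maximum weight matching. \emph{Theoret. Comput. Sci.} 389, 2007.

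\bibitem[Min60]{Min60} G.~J. Minty. Monotone networks. \emph{Proc. Roy. Soc. London A} 257, 1960.

\bibitem[Orl93]{Orl93} J.~B. Orlin. A faster strongly polynomial minimum cost flow algorithm. \emph{Oper. Res.} 41, 1993.

\bibitem[Orl13]{Orl13} J.~B. Orlin. Max flows in $O(nm)$ time, or better. \emph{STOC}, 2013.

\bibitem[Sch71]{Sch71} A.~Sch\"onhage. Schnelle Berechnung von Kettenbruchentwicklungen. \emph{Acta Informatica} 1, 1971.

\bibitem[ST83]{ST83} D.~D. Sleator, R.~E. Tarjan. A data structure for dynamic trees. \emph{J. Comput. System Sci.} 26, 1983.

\bibitem[Tar83]{Tar83} R.~E. Tarjan. An improved algorithm for hierarchical clustering using strong components. \emph{Inform. Process. Lett.} 17, 1983.

\bibitem[Tar85]{Tar85} \'E.~Tardos. A strongly polynomial minimum cost circulation algorithm. \emph{Combinatorica} 5, 1985.

\bibitem[VY96]{VY96} S.~A. Vavasis, Y.~Ye. A primal-dual interior point method whose running time depends only on the constraint matrix. \emph{Math. Programming} 74, 1996.

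\end{thebibliography}
\end{document}
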